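\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Att}{\mathscr{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\numberwithin{equation}{section}

\title[Recognizing the Harnack inequality]{The Harnack inequality for H\"ormander operators is neither finitely determined nor decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

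\begin{document}

\begin{abstract}
We ask when the non-negative solutions of a H\"ormander equation
$$\LL u=\sum_{j=1}^m X_j^2u+X_0u=0$$
satisfy $\sup_K u\le Cu(x_0)$ on a full neighborhood $K$ of $x_0$. We give a polynomial operator in $\R^5$ that has this property and loses it under perturbations vanishing at $x_0$ to any prescribed order. For polynomial operators, neither the property nor its failure is recursively enumerable. The same constructions answer in the negative Agrachev's two questions on small-time local controllability, and show that small-time local controllability is undecidable, already for one input. For bigraded evolution operators, we characterize algebraically the connectivity condition behind the parabolic Harnack inequality in the left invariant case, and we prove that it is undecidable without left invariance.
\end{abstract}

\maketitle

\section{Introduction}

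The operators studied here have the form
\begin{equation}\label{op}
\LL=\sum_{j=1}^m X_j^2+X_0,
\end{equation}
where $X_0,\dots,X_m$ are real analytic vector fields in $\R^n$ subject to H\"ormander's condition \cite{Hor}:
\begin{itemize}
\item[(H)] {\it the Lie algebra generated by $X_0,\dots,X_m$ has rank $n$ at every point.}
\end{itemize}
We say that $\LL$ has the {\it Harnack property at $x_0$} if every open neighborhood $\Omega$ of $x_0$ contains a compact neighborhood $K$ of $x_0$ such that
\begin{equation}\label{harnack}
\sup_K u\le C\,u(x_0)
\end{equation}
for some constant $C$ and all non-negative solutions of $\LL u=0$ in $\Omega$. The Laplacian has this property and the heat operator does not. The operator $\partial_{x_1}^2+x_1\partial_{x_2}$ has it at the origin \cite{KP}, although it is parabolic wherever $x_1\ne0$.

Condition (H) guarantees hypoellipticity near a point by means of finitely many commutators. One would like a criterion of the same kind for the Harnack property. Our main results show that there is none.

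\begin{theorem}\label{T1}
In $\R^5$, with coordinates $(\rho,y_1,y_2,y_3,z)$, let
\begin{equation}\label{ex}
\LL=\partial_\rho^2+\partial_{y_1}^2+y_1\partial_{y_2}+y_2\partial_{y_3}
+\big((3y_1y_3+y_2^2)^2-\rho^2y_2^4\big)\partial_z .
\end{equation}
Then $\LL$ satisfies {\rm(H)} and has the Harnack property at the origin. For every integer $M\ge2$, the operator $\LL+\rho^{2M}\partial_z$ satisfies {\rm(H)} and does not have the Harnack property at the origin.
\end{theorem}

The commutators of length at most $2M$ take the same values at the origin for these two operators. The next theorem shows that knowing all the coefficients does not help.

\begin{theorem}\label{T2}
There are an integer $N$ and a polynomial $P_e(\rho,y_1,y_2)$ with integer coefficients in the variables $e,\rho\in\R$ and $y_1,y_2\in\R^N$, such that the operators
$$\LL_e=\partial_\rho^2+\Delta_{y_1}+y_1\cdot\nabla_{y_2}+P_e(\rho,y_1,y_2)\,\partial_z,\qquad e\in\N,$$
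satisfy {\rm(H)}, and the set of $e$ for which $\LL_e$ has the Harnack property at the origin is $\Pi^0_2$-complete. In particular, neither this set nor its complement is recursively enumerable.
\end{theorem}

Thus no effective list of verifiable sufficient conditions covers all the operators that have the property. No such list of obstructions covers all those that lack it.

Both theorems are proved through the {\it propagation set} $\PP(x_0,\Omega)$. It consists of the endpoints of the paths in $\Omega$ that start at $x_0$ and satisfy
$$\dot\gamma=\mu X_0(\gamma)+\sum_{j=1}^m v_jX_j(\gamma),$$
with $\mu\ge0$ and $v_1,\dots,v_m$ piecewise constant. Kogoj and Polidoro \cite{KP} proved \eqref{harnack} for every compact $K$ in the interior of $\overline{\PP(x_0,\Omega)}$, extending results of \cite{CNP,CMP}. They singled out the description of this set as the main step in applying their theorem, and referred to Control Theory for it.

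Our constructions settle the corresponding questions in Control Theory. Let $\Att(T)$ be the set of points reached from the origin, in time at most $T$, by the system
\begin{equation}\label{cs}
\dot x=X_0(x)+\sum_{j=1}^m v_jX_j(x),\qquad |v_j|\le1,
\end{equation}
with measurable controls. The system is {\it small-time locally controllable} (STLC) if the origin is interior to $\Att(T)$ for every $T>0$. Agrachev \cite{Ag} asked two questions about an analytic STLC system. Does $\Att(T)$ contain the ball of radius $T^M$ about the origin, for some $M$ and all small $T$? Is there an $M$ such that every system with the same Taylor polynomials of order $M$ is STLC?

\begin{corollary}\label{cor}
Both questions have a negative answer. There are polynomial STLC systems, one in $\R^5$ with $m=2$ and one in $\R^9$ with $m=1$, such that
\begin{itemize}
\item[$(i)$] for small $T$, the set $\Att(T)$ does not contain the ball of radius $\exp(-\frac1{2T})$ about the origin;
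\item[$(ii)$] for every $M$, some polynomial system with the same Taylor polynomials of order $M$ at the origin is not STLC.
\end{itemize}
Moreover, STLC is $\Pi^0_2$-hard, hence undecidable, for polynomial systems with integer coefficients, one input, and suitable fixed dimension and degree.
\end{corollary}

For an evolution operator $\LL-\partial_t$ the drift is $Y=X_0-\partial_t$, and the analogous question concerns the following condition:
\begin{itemize}
\item[(C)] {\it for every $(x,t)$, the closure of $\PP((x,t),\R^{n+1})$ contains $\R^n\times\,]-\infty,t[$.}
\end{itemize}
Under H\"ormander's condition the closure can be omitted, by Krener's theorem \cite[Chapter 8]{AS}. This is the connectivity hypothesis from which Kogoj and Lanconelli \cite{KL} derive a scale invariant parabolic Harnack inequality on homogeneous groups.

Let $\g$ be the Lie algebra generated by $X_1,\dots,X_m,Y$. Let $\g_{d,k}$ be the span of the commutators with $d$ entries among $X_1,\dots,X_m$ and $k$ entries equal to $Y$. We call $\LL-\partial_t$ {\it bigraded} if it satisfies (H) in $\R^{n+1}$ and $\g$ is finite dimensional and is the direct sum of the $\g_{d,k}$. Homogeneous Kolmogorov operators and heat operators on Carnot groups are bigraded. For $\theta\ge0$ we give $\g_{d,k}$ the {\it weight} $k-\theta d$. We denote by $\mathfrak a_\theta$ the part of $\g$ of weight $0$, and by $\kk_\theta$ the subalgebra generated by the elements of weight less than $1$.

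\begin{theorem}\label{T3}
$(i)$ Let $\LL-\partial_t$ be bigraded, with $X_1,\dots,X_m,Y$ left invariant on a Lie group $(\R^{n+1},\circ)$. Then {\rm(C)} holds if and only if, for every $\theta\ge0$ and every $\lambda\in\g^*$ vanishing on $\kk_\theta$, the polynomial
\begin{equation}\label{crit}
\mathfrak a_\theta\ni A\longmapsto\lambda\big(\exp(\ad A)Y\big)
\end{equation}
is constant or unbounded below.

$(ii)$ Without left invariance, no algorithm decides {\rm(C)}, even for bigraded polynomial operators with integer coefficients that are homogeneous of degree two under a group of dilations.
\end{theorem}

Only finitely many $\theta$ have $\mathfrak a_\theta\neq0$. For rational structure constants, the criterion in $(i)$ is therefore decidable by the Tarski--Seidenberg theorem. We do not know whether (C) is decidable on homogeneous groups that are not bigraded, nor whether Theorem \ref{T1} has an analogue in dimension $3$ or $4$.

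Sufficient conditions for STLC in terms of commutators were given by Sussmann \cite{Su} and by Agrachev and Gamkrelidze \cite{AG}, among others. For obstructions, and for the role of interpolation inequalities in them, see Beauchard and Marbach \cite{BM}. Jafarpour \cite{Ja} proved that polynomial growth of $\Att(T)$ implies finite determinacy. Sontag \cite{So} and Kawski \cite{Ka} proved that deciding controllability is NP-hard. To our knowledge, Agrachev's questions and the decidability of STLC had remained open.

Theorem \ref{T1} rests on an integral inequality that fails only by a logarithm, as critical Hardy inequalities do. The variable $\rho$ is used as in Coron's return method \cite{Co}. For Theorem \ref{T2} we build a Pfaffian system whose closed orbits detect the solutions of a Diophantine equation. The use of $\sin\pi\nu$ to pass from integer to real unknowns goes back to Richardson \cite{Ri}. The sufficiency in Theorem \ref{T3}$(i)$ uses the enlargement technique of Jurdjevic and Kupka \cite{JK}, with weights as in \cite{Su}. Related cones of commutators are studied in \cite{Ag2}.

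Section 2 lists the known results that we use. In Section 3 we study Kolmogorov operators with one additional transport term, and in Section 4 we construct the Pfaffian system. The main results are proved in Section 5. Section 6 applies the criterion of Theorem \ref{T3} to two families of operators.

\section{Some recalls from Control Theory and from Logic}

\subsection{Propagation sets}\mbox{}\\
The following is a special case of \cite[Theorem 1]{KP}. The hypoellipticity assumptions made there follow from (H) by \cite{Hor}.

\begin{known}\label{KP}
Let $\LL=\sum_{j=1}^m\partial_{x_j}^2+X_0$, $m\ge1$, satisfy {\rm(H)}. Let $\Omega$ be a bounded open set, $x_0\in\Omega$, and let $K$ be a compact subset of $\Omega$ interior to $\overline{\PP(x_0,\Omega)}$. Then \eqref{harnack} holds for all non-negative solutions in $\Omega$, with $C$ independent of $u$.
\end{known}

For small $T$ the trajectories of \eqref{cs} stay in a given neighborhood $\Omega$ of the origin. They are uniform limits of trajectories with piecewise constant controls, so $\Att(T)\subseteq\overline{\PP(0,\Omega)}$. Hence, for the operators of Theorem \ref{KP}, {\it STLC implies the Harnack property at the origin.}

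The questions in \cite{Ag} are phrased for finite families of vector fields. An analytic system \eqref{cs} is STLC if and only if the family $\{X_0\pm X_1\pm\dots\pm X_m\}$ is, see \cite[Section 2]{Su}. So Corollary \ref{cor} applies to that formulation.

\subsection{Closed semigroups}\label{wedge}\mbox{}\\
Let $S$ be a closed subsemigroup of a Lie group, containing the identity, and let
$$\mathfrak w=\{A : \exp(sA)\in S\text{ for all }s\ge0\},\qquad \hh=\mathfrak w\cap(-\mathfrak w).$$
Then $\mathfrak w$ is a closed convex cone, $\hh$ is a subalgebra, and $\exp(\ad A)\mathfrak w=\mathfrak w$ for every $A\in\hh$, see \cite{HHL}.

\subsection{Diophantine sets}\mbox{}\\
Let $(W_e)_{e\in\N}$ be the standard enumeration of the recursively enumerable sets of positive integers. The set $\{e:W_e\ne\emptyset\}$ is not recursive, and the set $\{e: W_e\text{ is infinite}\}$ is $\Pi^0_2$-complete \cite{Soa}. We use the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma} in the following form.

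\begin{known}\label{DPRM}
There is a polynomial $D\in\Z[e,\nu_1,\dots,\nu_l]$, even in each of $\nu_2,\dots,\nu_l$, such that for $e\in\N$ and $\nu_1\in\Z$
$$\nu_1\in W_e\iff D(e,\nu)=0\ \text{ for some }\nu_2,\dots,\nu_l\in\Z .$$
\end{known}

This follows from the usual statement by writing $\nu_1-1$ and each non-negative unknown as a sum of four squares. The polynomial $D$ is fixed from now on.

\section{Kolmogorov operators with one more variable}

Let $k\ge2$, let $y=(y_1,\dots,y_k)\in(\R^N)^k$, and let $P(\rho,y)$ be a polynomial. We consider the operator
\begin{equation}\label{LP}
\LL=\partial_\rho^2+\Delta_{y_1}+\sum_{i=1}^{k-1}y_i\cdot\nabla_{y_{i+1}}+P(\rho,y)\,\partial_z
\end{equation}
and its control system
\begin{equation}\label{sys}
\dot\rho=v_0,\qquad \dot y_1=v,\qquad \dot y_{i+1}=y_i,\qquad \dot z=P(\rho,y).
\end{equation}

If $\partial_\rho^2P\not\equiv0$, then $\LL$ and $\LL-\partial_t$ satisfy (H). Indeed, let $x$ be any space coordinate other than $z$. Commuting the diffusion fields repeatedly with the drift gives a field $\partial_x+a\,\partial_z$, with $a$ independent of $z$. The Lie algebra also contains $(\partial_\rho^2P)\partial_z$. Commuting this field with the previous ones differentiates its coefficient, and eventually gives a non-zero multiple of $\partial_z$.

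We first give a condition that rules out the Harnack property.

\begin{lemma}\label{barrier}
Let $\LL=\sum_{j\le m}\partial_{x_j}^2+X_0$ satisfy {\rm(H)}, with $X_0=\sum_{i>m}b_i\partial_{x_i}$. Suppose that near the origin there is a $C^1$ function $\Phi$, independent of $x_1,\dots,x_m$, such that
$$\Phi(0)=0,\qquad \nabla\Phi(0)\ne0,\qquad X_0\Phi\ge0 .$$
Then \eqref{cs} is not STLC and $\LL$ does not have the Harnack property at the origin.
\end{lemma}

\begin{proof}
The function $\Phi$ does not decrease along trajectories near the origin, and it takes negative values in every neighborhood of the origin. This proves the first claim.

Let $\Omega$ be a small open cube centered at the origin. Cut off $X_0$ outside a neighborhood of $\overline\Omega$. Let $Z_s$ be the diffusion generated by $\LL$, with semigroup $T_s$, and let $\tau$ be its exit time from $\Omega$. The first coordinate of $Z_s$ is a Brownian motion. So $\tau$ is almost surely finite and $\mathbf P_x(\tau\le s)>0$ for all $s>0$. Set
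$$u(x)=\mathbf P_x\big(\Phi(Z_\tau)<0\big)\quad\text{for }x\in\Omega,\qquad u=0\quad\text{elsewhere}.$$
By the Markov property, $|T_su(x)-u(x)|\le\mathbf P_x(\tau\le s)=o(s)$, locally uniformly in $\Omega$. Pairing with a test function shows that $\LL u=0$ in the sense of distributions. Hence $u$ agrees almost everywhere with a smooth solution $\tilde u\ge0$.

Since $\Phi$ depends only on coordinates of $Z_s$ that are $C^1$ in time,
$$\Phi(Z_\tau)=\Phi(x)+\int_0^\tau X_0\Phi(Z_s)\,ds\in[\Phi(x),\Phi(x)+C\tau].$$
Therefore $u=0$ where $\Phi>0$, and $u>0$ where $\Phi<0$. The origin lies in the closure of both open sets. So $\tilde u(0)=0$, while $\tilde u$ does not vanish identically in any neighborhood of the origin.
\end{proof}

Next we attach to \eqref{sys} a system with a single input $v_*$. For a real function $w(t)$ and $1\le j\le N$, put
$$B_0[w]=16w^2w'''-36ww'w''+21(w')^3,\qquad B_j[w]=B_0[w]^3\,(w')^{2(N-j)}(ww'')^j,$$
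and let $B=(B_1,\dots,B_N)$. The new system has the additional state variables $w,w',w'',w'''$, and reads
\begin{equation}\label{sys1}
w^{(4)}=v_*,\qquad \dot\rho=w,\qquad \dot y_1=B[w],\qquad \dot y_{i+1}=y_i,\qquad \dot z=P(\rho,y).
\end{equation}
We need three facts about $B$.
\begin{itemize}
\item[(B1)] Each monomial of $B$ has the odd degree $q=2N+9$ and contains $q$ derivatives in total.
\item[(B2)] $B[w]=0$ for $w=c\,(t-t_0)^4(t_1-t)^4$. Indeed $B_0[w]=64\,w^{11/4}(w^{1/4})'''$ where $w>0$.
\item[(B3)] There are $\phi_1,\dots,\phi_N\in W^{4,\infty}(0,1)$, with zero mean and vanishing at $0$ and $1$ together with three derivatives, such that the vectors $\beta_i=\int_0^1B[\phi_i]$ form a basis of $\R^N$.
\end{itemize}
To prove (B3), suppose that $\int\sum_j c_jB_j[\phi]=0$ for all $\phi\in C_c^\infty(]0,\frac12[)$. Then the Euler--Lagrange expression of $\sum_j c_jB_j$ vanishes identically. Its coefficient of $w^{(6)}$ is a non-zero multiple of $w^4B_0\sum_j c_j(w')^{2(N-j)}(ww'')^j$, so all $c_j$ are zero. This gives a basis $\beta_i$ with $\phi_i\in C_c^\infty(]0,\frac12[)$. We then correct the mean of $\phi_i$ by a function as in (B2), placed on $[\frac12,1]$.

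We call $r\in\R$ an {\it indefinite value} if, for every $T>0$, the functional
$$J_r(f)=\int P\big(r,f^{(k-1)},\dots,f',f\big)\,dt$$
takes both signs on $C_c^\infty(]0,T[,\R^N)$.

\begin{lemma}\label{control}
Let $P$ be homogeneous of degree $d\ge1$ in $y$. If there are indefinite values arbitrarily close to $0$, then \eqref{sys} and \eqref{sys1} are STLC.
\end{lemma}

\begin{proof}
Fix $T>0$. Let $x_r$ be the point with $\rho=r$ and all other coordinates zero. We can steer the origin to $x_r$ in time $T$ while keeping $y=0$ and $z=0$. In \eqref{sys} we take $v_0=r/T$ and $v=0$. In \eqref{sys1} we take $w=c\,t^4(T-t)^4$ with $\int_0^Tw=r$. The opposite control steers $x_r$ back to the origin. We fix an indefinite value $r$ so small that these controls are bounded by $\frac12$.

Let $\Sigma$ be the affine space through $x_r$ in which only $y$ and $z$ vary. It is enough to reach from $x_r$, in time $2T$, a neighborhood of $x_r$ in $\Sigma$. To see this, let $x$ be close to the origin. The coordinates other than $y,z$ obey a controllable linear system. So a small correction of the return control takes them from their values on $\Sigma$ to their values at $x$. Integrating backward from $x$ with this control, we arrive at a point of $\Sigma$ that tends to $x_r$ as $x\to0$. Thus $x\in\Att(4T)$.

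{\it The system \eqref{sys}.} We keep $\rho=r$. Choose $f_\pm\in C_c^\infty(]0,T[,\R^N)$ with $J_r(f_\pm)=\pm1$, and let $p=(y,z)$ be given. On $[T,2T]$ let $f$ be the polynomial of degree at most $2k-1$ for which $(f^{(k-1)},\dots,f)$ equals $0$ at $T$ and $y$ at $2T$. It changes the last coordinate by a polynomial $c(y)$, with $c(0)=0$. On $[0,T]$ let $f=|z-c(y)|^{1/d}f_\pm$, the sign being that of $z-c(y)$. The control $v_p=f^{(k)}$ steers $0$ to $p$. It depends continuously on $p$ in $L^\infty$ and vanishes for $p=0$, so it is admissible for small $p$.

{\it The system \eqref{sys1}.} Let $|p|\le1$. Divide $[0,2T]$ into $\ell$ equal intervals $I$, and each $I$ into $N$ equal parts $[t_i,t_i+h]$. Write $\int_Iv_p=\sum_ic_i\beta_i$, and on the $i$-th part set
$$w_p(t)=a_i\,\phi_i\big((t-t_i)/h\big),\qquad a_i^q\,h^{1-q}=c_i .$$
Since $q$ is odd, $w_p$ is well defined and depends continuously on $p$ in $W^{4,\infty}$. By (B1) we have $\int_IB[w_p]=\int_Iv_p$ and $\int_I|B[w_p]|=O(1/\ell)$. Hence the primitive of $B[w_p]$ tends to that of $v_p$ as $\ell\to\infty$, uniformly in $t$ and $p$. Let $E_0(p)$ be the final value of $(y,z)$ produced by $w_p$ when $\rho$ is frozen at $r$ in the last equation. We fix $\ell$ so that $|E_0(p)-p|\le\frac14$.

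Now use $w=aw_p$ in the true system, starting from $x_r$, with $a>0$ small. The control is admissible. We have $\rho=r+O(a)$ throughout, and the endpoint lies in $\Sigma$ by (B3). Write its coordinates $(y,z)$ as $(a^q\bar y,a^{qd}\bar z)$ and put $E_a(p)=(\bar y,\bar z)$. By homogeneity, $E_a\to E_0$ uniformly as $a\to0$. So $|E_a(p)-p|\le\frac12$ for small $a$. If $|p^*|\le\frac12$, Brouwer's theorem gives a fixed point of $p\mapsto p^*+p-E_a(p)$ in the closed unit ball. Therefore the image of $E_a$ contains a neighborhood of $0$.
\end{proof}

\section{The Pfaffian system of a Diophantine equation}

Let $\Xi=\C\times\C^l\times\C^l\times\R^l$, regarded as a real vector space, with points $\xi=(\zeta,a,b,\nu)$. Put $\omega=\operatorname{Im}(\bar\zeta\,d\zeta)$. For $e\in\N$ and $\rho\in\R$, let $\Theta$ be the vector valued one-form on $\Xi$ with components
\begin{equation}\label{Theta}
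\begin{gathered}
d\nu_j,\qquad d\zeta-i\zeta\omega,\qquad da_j-i\nu_ja_j\omega,\qquad (2-\bar\zeta)(db_j+\omega)-2a_j\omega,\\
D(e,\nu)\,\omega,\qquad (\rho\nu_1-1)\,\omega,
\end{gathered}
\end{equation}
where $1\le j\le l$. We write $R=2+e+|\xi|$. An inequality between moduli of one-forms is meant to hold on every tangent vector.

\begin{lemma}\label{pfaff}
There is an integer $\kappa$, depending only on $D$, for which the following holds.
\begin{itemize}
\item[$(i)$] If $1/\rho\in W_e$, there is a smooth $2\pi$-periodic curve $\xi(t)$ with $\Theta(\dot\xi)=0$ and $\omega(\dot\xi)=1$.
\item[$(ii)$] If $W_e$ is finite, there are $\delta>0$ and $F\in C^\infty(\Xi,\R)$ such that
$$|F|+|\nabla F|\le R^\kappa,\qquad |\omega-dF|\le R^\kappa|\Theta|\quad\text{whenever }|\rho|<\delta .$$
If $W_e$ is empty, this holds with the last component of $\Theta$ omitted.
\end{itemize}
\end{lemma}

\begin{proof}
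$(i)$ By Theorem \ref{DPRM} there is a zero $\nu$ of $D(e,\cdot)$ with non-negative integer entries and $\nu_1=1/\rho$. Keep $\nu$ constant, and set $\zeta=\exp(it)$ and $a_j=(2\zeta)^{\nu_j}$. The only equations left are
$$\dot b_j=\frac{2a_j}{2-\bar\zeta}-1=\sum_{h\ge0}(2\zeta)^{\nu_j-h}-1 .$$
The right-hand side has zero mean, so $b_j$ is periodic.

$(ii)$ Call a function {\it moderate} if it is bounded, together with its gradient, by a power of $R$ whose exponent depends only on $D$. Write $\alpha\equiv\beta$ if $|\alpha-\beta|$ is at most $|\Theta|$ times such a power. Since $R\ge2$, constants are absorbed. Congruences can be added, and multiplied by moderate functions.

Multiply $d\zeta\equiv i\zeta\omega$ by $\bar\zeta$ and take real and imaginary parts. This gives $d|\zeta|^2\equiv0$ and $(1-|\zeta|^2)\omega\equiv0$. Fix a smooth function $\chi$ of $|\zeta|^2$, equal to $1$ near $|\zeta|=1$ and supported in $|\zeta|<\frac32$. Then $d\chi\equiv0$ and $\chi\omega\equiv\omega$. Define
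$$G_j=\sum_{h\ge0}\frac{\sin\pi\nu_j}{i(\nu_j-h)}\Big(\frac{\bar\zeta}{2}\Big)^h .$$
The coefficients are smooth in $\nu_j\in\R$. They and their first derivatives are bounded uniformly in $h$. So $G_j$ is smooth and moderate for $|\zeta|\le\frac32$. In that region, the relations $d\nu_j\equiv0$, $da_j\equiv i\nu_ja_j\omega$ and $d\bar\zeta\equiv-i\bar\zeta\omega$ give
$$d(a_jG_j)\equiv\sin(\pi\nu_j)\,\frac{2a_j}{2-\bar\zeta}\,\omega\equiv\sin(\pi\nu_j)\,(db_j+\omega).$$
Consequently $H_j=\chi\operatorname{Re}(a_jG_j-b_j\sin\pi\nu_j)$ is moderate on $\Xi$, and
\begin{equation}\label{dH}
dH_j\equiv\sin(\pi\nu_j)\,\omega .
\end{equation}

If $W_e$ is empty, put $\psi=0$. Otherwise let $\nu_*=\max W_e$ and $\delta=1/(2\nu_*+4)$. Choose a smooth function $\psi(\nu_1)$ with values in $[0,1]$ and $|\psi'|\le2$, equal to $1$ for $|\nu_1|\le\nu_*+1$ and to $0$ for $|\nu_1|\ge\nu_*+2$. For $|\rho|<\delta$ we have $|\rho\nu_1-1|\ge\psi/2$, so that $\psi\omega\equiv0$. This is the only use of the last component of $\Theta$. Set
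$$S(\nu)=\sum_{j=1}^l\sin^2\pi\nu_j+D(e,\nu)^2+\psi(\nu_1)^2 .$$

We claim that $1/S$ is moderate. Where $\psi=1$ we have $S\ge1$. Elsewhere, let $\nu'\in\Z^l$ be a lattice point nearest to $\nu$. Then $\nu_1'\notin W_e$, and so $|D(e,\nu')|\ge1$. Since $2|\nu_j-\nu'_j|\le|\sin\pi\nu_j|$,
$$1\le|D(e,\nu)|+CR^{\deg D}|\nu-\nu'|\le C'R^{\deg D}\sqrt S,$$
with $C,C'$ depending only on $D$. As $S$ is moderate, the claim follows.

The function $F=S^{-1}\sum_j\sin(\pi\nu_j)H_j$ is therefore moderate. By \eqref{dH} and $d\nu\equiv0$,
$$dF\equiv S^{-1}\sum_j\sin^2(\pi\nu_j)\,\omega=\omega-S^{-1}(D^2+\psi^2)\,\omega\equiv\omega .$$
\end{proof}

We now make these data homogeneous, so that they can be seen arbitrarily close to the origin. Let $\R^N=\R\times\Xi$. For $y=(y_1,y_2)\in\R^N\times\R^N$ write
$$y_2=(s,\,s\xi),\qquad y_1=(\dot s,\,\dot s\xi+s\dot\xi).$$
For $s\ne0$ this defines $\xi$ and $\dot\xi$ as rational functions of $y$. They are homogeneous of degree $0$, and their denominators are powers of $s$. Fix an integer $L\ge\kappa+2$ so large that
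$$\alpha=s^{2L}\omega(\dot\xi),\qquad Q=s^{2L}|\Theta(\dot\xi)|^2+s^{2L-2}\dot s^2$$
are polynomials in $(e,\rho,y)$. They have integer coefficients and are homogeneous of degree $2L$ in $y$. Moreover $\alpha$ is linear and $Q$ is quadratic in $y_1$. Let $Q^0$ be defined as $Q$, with the last component of $\Theta$ omitted. Put $\Lambda=(2L+1)(3+e)^\kappa$.

\begin{lemma}\label{homog}
If $W_e$ is finite, there are $\delta>0$ and a $C^1$ function $\widehat F(y_2)$ on $\R^N$ such that, for $|\rho|<\delta$,
$$|\widehat F|\le\Lambda|y_2|^{2L},\qquad |\alpha-y_1\cdot\nabla\widehat F|\le\Lambda|y_2|^L\sqrt Q .$$
If $W_e$ is empty, $Q$ can be replaced by $Q^0$.
\end{lemma}

\begin{proof}
Take $F$ from Lemma \ref{pfaff}. Set $\widehat F=s^{2L}F(\xi)$ for $s\ne0$, and $\widehat F=0$ for $s=0$. We have $R\le(3+e)|y_2|/|s|$, which gives the first inequality. It also shows that $\widehat F$ and its gradient are locally $O(|s|^{2L-\kappa-2})$, so $\widehat F$ is $C^1$. For $s\ne0$,
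$$\alpha-y_1\cdot\nabla\widehat F=s^{2L}(\omega-dF)(\dot\xi)-2Ls^{2L-1}\dot s\,F .$$
The modulus of the right-hand side is at most $(2L+1)R^\kappa|s|^L\sqrt Q\le\Lambda|y_2|^L\sqrt Q$. The case $s=0$ follows by continuity.
\end{proof}

\section{Propagation sets and proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T1}]
The operators are of the form \eqref{LP}, with $N=1$, $k=3$ and $\partial_\rho^2P\not\equiv0$, so they satisfy (H). For \eqref{ex} the polynomial $P$ is homogeneous of degree $4$ in $y$, and
$$J_r(f)=\int\big(3ff''+(f')^2\big)^2dt-r^2\int(f')^4dt .$$
The two integrals scale in the same way under affine changes of $t$. So the position and length of the support of $f$ are irrelevant. Clearly $J_r$ takes positive values when $r$ is small. To find negative values, fix $g\in C_c^\infty(\R)$, $g\not\equiv0$, and set
$$f(t)=t^{3/4}g(\eta\log t),\qquad t>0,$$
with $\eta>0$ small. On the support of $f$,
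$$f'=t^{-1/4}\big(\tfrac34g+O(\eta)\big),\qquad f''=t^{-5/4}\big(-\tfrac3{16}g+O(\eta)\big),$$
and hence $3ff''+(f')^2=t^{-1/2}O(\eta)$. The support has measure $O(1/\eta)$ with respect to $dt/t$. Thus the first integral in $J_r(f)$ is $O(\eta)$, while the second is at least $c/\eta$ with $c>0$. So every small $r\ne0$ is indefinite. By Lemma \ref{control} and Theorem \ref{KP}, $\LL$ has the Harnack property at the origin.

Now let $X_0$ be the drift of $\LL+\rho^{2M}\partial_z$. For $\eps>0$ put
$$U=3y_1y_3+y_2^2,\qquad H=y_3\,y_2|y_2|^{2+\eps},\qquad \mu=\frac{3+\eps}{\eps}.$$
We have $X_0H=|y_2|^{2+\eps}\big(y_2^2+(3+\eps)y_1y_3\big)$, that is,
\begin{equation}\label{ident}
\tfrac3\eps\,X_0H=\mu\,U|y_2|^{2+\eps}-|y_2|^{4+\eps}.
\end{equation}
Take $\eps=4/(M-1)$. Distinguishing the cases $y_2^4\le\rho^{2M-2}$ and $y_2^4>\rho^{2M-2}$, we find $\rho^2y_2^4\le\rho^{2M}+|y_2|^{4+\eps}$. Therefore $\Phi=z-\frac6\eps H$ satisfies
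\begin{align*}
X_0\Phi&\ge U^2-2\mu\,U|y_2|^{2+\eps}+|y_2|^{4+\eps}\\
&=\big(U-\mu|y_2|^{2+\eps}\big)^2+|y_2|^{4+\eps}\big(1-\mu^2|y_2|^\eps\big).
\end{align*}
This is non-negative near the origin, and Lemma \ref{barrier} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
With the notation of Section 4, define
$$P_e=\Lambda^2|y_2|^{2L}+Q+\alpha .$$
This polynomial is homogeneous of degree $2L$ in $y$, and $\partial_\rho^2P_e\not\equiv0$. We show that $\LL_e$ has the Harnack property at the origin if and only if $W_e$ is infinite.

If $W_e$ is finite, let $\Phi=z-\widehat F(y_2)$. For $|\rho|<\delta$, Lemma \ref{homog} gives
$$X_0\Phi\ge\Lambda^2|y_2|^{2L}+Q-\Lambda|y_2|^L\sqrt Q\ge0 .$$
By Lemma \ref{barrier}, the Harnack property fails.

Next let $1/r\in W_e$. We prove that $r$ is indefinite. Let $\xi(t)$ be the curve of Lemma \ref{pfaff}$(i)$ and put $\gamma(t)=(1,\xi(t))\in\R^N$. Given $T>0$, put $h=T/5$. For $j\in\Z$ define a Lipschitz curve $f_j$ as follows. It vanishes outside $[h,4h]$, it is affine on $[h,2h]$ and on $[3h,4h]$, and
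$$f_j(t)=\gamma(2\pi jt/h)\qquad\text{for }2h\le t\le3h .$$
On $[2h,3h]$ we have $Q=0$ and $\alpha=2\pi j/h$ along $y=(f_j',f_j)$, and $|f_j|$ is bounded independently of $j$. The other pieces do not depend on $j$. Hence
\begin{equation}\label{spin}
J_r(f_j)=2\pi j+O(1)\qquad\text{as }j\to\pm\infty .
\end{equation}
Mollifying $f_j$ changes $J_r(f_j)$ arbitrarily little, by dominated convergence. So $r$ is indefinite.

If $W_e$ is infinite, these values $r$ accumulate at $0$. The Harnack property follows from Lemma \ref{control} and Theorem \ref{KP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For small $T$, a trajectory of \eqref{sys1} from the origin projects onto a trajectory of \eqref{sys} whose controls $w$ and $B[w]$ are bounded by $1$. So \eqref{sys1} is not STLC when \eqref{sys} is not. By Lemmas \ref{barrier} and \ref{control} and the preceding proof, the system \eqref{sys1} with $P=P_e$ is STLC if and only if $W_e$ is infinite. This is the last claim.

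Now take $P$ as in \eqref{ex}. The systems \eqref{sys} and \eqref{sys1} have dimensions $5$ and $9$. By the proof of Theorem \ref{T1} both are STLC, and neither remains so when $\rho^{2M}$ is added to $P$. This proves $(ii)$.

It suffices to prove $(i)$ for \eqref{sys}. Consider a trajectory from the origin, of duration at most $T\le\frac18$, that ends with $y=0$. Along it $|\rho|\le T$ and $|y_2|\le1$. Integrating \eqref{ident}, which does not involve $P$, and using the Cauchy--Schwarz inequality, we get
$$\int|y_2|^{4+\eps}=\mu\int U|y_2|^{2+\eps},\qquad\text{whence}\qquad\int|y_2|^{4+\eps}\le\mu^2\int U^2 .$$
Comparing $|y_2|$ with $\exp(-1/\eps)$ shows that $y_2^4\le3|y_2|^{4+\eps}+\exp(-4/\eps)$. Choose $\eps=8T$, so that $T\mu\le\frac12$. The final value of $z$ then satisfies
$$z\ge\int U^2-T^2\int y_2^4\ge(1-3T^2\mu^2)\int U^2-T^3\exp\big(-\tfrac1{2T}\big)\ge-T^3\exp\big(-\tfrac1{2T}\big).$$
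This proves $(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}$(i)$]
The group is simply connected and nilpotent. Let $\nn$ be the sum of the $\g_{d,k}$ with $d\ge1$. Then $\g=\nn\oplus\R Y$, and the cosets of $\exp\nn$ are the level sets of $t$.

Fix $\theta\ge0$. Write $\kk=\kk_\theta$, and let $\g^w$ be the part of $\g$ of weight $w$. The subalgebra $\kk$ is graded, lies in $\nn$ and contains $X_1,\dots,X_m$. It splits as $\kk^+\oplus\g^0\oplus\kk^-$ according to the sign of the weight. Let $V\subseteq\g^1$ be the linear span of $\exp(\ad\g^0)Y$. We first show that
\begin{equation}\label{alg}
\g^1\subseteq V+\kk .
\end{equation}
Let $V'$ be the smallest subspace that contains $Y$ and is invariant under $\ad(\kk^+\oplus\g^0)$. It is the sum of $V$ and of spaces of weight greater than $1$. We have $[\kk^-,Y]\subseteq\kk$, because these commutators have weight less than $1$. By the Poincar\'e--Birkhoff--Witt theorem, the $\kk$-module generated by $Y$ then lies in $V'+\kk$. In particular $[\kk,V']\subseteq V'+\kk$. Let $\mathfrak p$ be the subalgebra generated by $V'$. The space $\kk+\mathfrak p$ is invariant under $\ad V'$, hence under $\ad\mathfrak p$, so it is a subalgebra. It contains the generators, and thus equals $\g$. Taking the parts of weight $1$ gives \eqref{alg}.

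{\it Sufficiency.} By left invariance, the closure $S$ of the propagation set of the identity is a semigroup. With the notation of Section \ref{wedge}, we have $Y\in\mathfrak w$ and $X_1,\dots,X_m\in\hh$. It is enough to prove that $\nn\subseteq\hh$.

Suppose not. Among the spaces $\g_{d,k}\not\subseteq\hh$ with $d\ge1$, choose one for which $\theta=(k-1)/d$ is minimal. Then $\theta\ge0$, since $\g_{d,0}\subseteq\hh$. By minimality $\hh$ contains all elements of weight less than $1$, and so it contains $\kk$. Hence $\mathfrak w$ contains the closed convex hull of $\exp(\ad\g^0)Y+\kk$. By hypothesis, every linear functional bounded below on this set is constant on it. So the set is an affine space, namely $Y+(V\cap\nn)+\kk$. Since $\mathfrak w$ is a closed cone, $(V\cap\nn)+\kk\subseteq\hh$. Now \eqref{alg} gives $\g_{d,k}\subseteq\hh$, a contradiction.

{\it Necessity.} Suppose that the polynomial \eqref{crit} is not constant and is bounded below by $-C$. We may assume that $\lambda$ vanishes on $\g^w$ for $w\ne1$. Let $\mathbb K=\exp\kk$ and $\mathbb H=\exp\bigoplus_{w\ge1}\g^w$. The Lie algebras of these subgroups span $\g$. As the group is nilpotent, the product map from $\mathbb H\times\mathbb K$ is a surjective submersion. The function $\lambda\circ\log$ is a homomorphism on $\mathbb H$ and vanishes on $\mathbb H\cap\mathbb K$. Hence
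$$\Phi(a\circ b)=\lambda(\log a),\qquad a\in\mathbb H,\ b\in\mathbb K,$$
defines a smooth function, whose differential at the identity is $\lambda$. It satisfies
$$X_j\Phi=0,\qquad Y\Phi(a\circ b)=\lambda(\Ad_bY).$$
Write $b=b^+\circ b^0\circ b^-$ according to the splitting of $\kk$. Then $\Ad_{b^-}Y\in Y+\kk$, and $\Ad_{b^+}$ changes $\Ad_{b^0}Y$ only by terms of weight greater than $1$. So $\lambda(\Ad_bY)=\lambda(\Ad_{b^0}Y)\ge-C$.

It follows that $\Phi\ge-C$ on the intersection of $S$ with the coset $\exp\nn\circ\exp Y$. Since \eqref{crit} is not constant, some $A\in\g^1\cap\nn$ has $\lambda(A)\ne0$. Then $\Phi(\exp(sA)\circ\exp Y)=s\lambda(A)+\lambda(Y)$ is unbounded below. So $S$ does not contain this coset, and (C) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}$(ii)$]
We use two more real variables $\sigma,\tau$. With the notation of Section 4, put $a=\sigma^4\tau^2+\rho^2\tau^4$ and
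\begin{gather*}
\widetilde P_e=6\Lambda^2a\,|y_2|^{2L}+\sigma^2\tau^4Q^0+\sigma^3\tau^3\alpha,\\
\widetilde\LL_e=\partial_\rho^2+\Delta_{y_1}+\rho\,\partial_\sigma+\sigma\partial_\tau+y_1\cdot\nabla_{y_2}+\widetilde P_e\,\partial_z .
\end{gather*}
The argument following \eqref{sys} shows that $\widetilde\LL_e-\partial_t$ satisfies (H). Give the variables $(\rho,\sigma,\tau,y_1,y_2,z,t)$ the weights $(1,3,5,1,3,6L+24,2)$. Then the diffusion fields are homogeneous of degree $1$, and $Y$ of degree $2$. With the weights $(1,1,1,1,1,2L+6,0)$ the degrees are $1$ and $0$. So the operator is homogeneous of degree two and bigraded. We show that it satisfies (C) if and only if $W_e\ne\emptyset$.

If $W_e$ is empty, let $\Phi=z-\sigma^3\tau^3\widehat F(y_2)$. We have $|X_0(\sigma^3\tau^3)|\le5a$ and
$$|\sigma\tau|^3\Lambda|y_2|^L\sqrt{Q^0}\le\Lambda^2a\,|y_2|^{2L}+\sigma^2\tau^4Q^0 .$$
By Lemma \ref{homog}, $X_0\Phi\ge0$ everywhere. So $\Phi$ never decreases along propagation paths, and (C) fails.

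If $W_e$ is not empty, let two points and a positive duration be given. The variables $(\rho,\sigma,\tau,y)$ obey a controllable linear system. We join their prescribed values by a trajectory with $y=0$ and $\sigma\tau\ge1$ on some interval $I$. Construct $f_j$ in $I$ as in the proof of Theorem \ref{T2}. As in \eqref{spin}, the integral of $\widetilde P_e$ over $I$ along $y=(f_j',f_j)$ equals $cj+O(1)$, with $c>0$. After mollification and multiplication by a constant, these curves give the integral any real value. Inserting one of them in $I$ adjusts the final value of $z$ and changes no other final coordinate. This proves (C).
\end{proof}

\section{Examples}

We apply the criterion of Theorem \ref{T3}$(i)$ to two families. In the first only $\theta=0$ matters. In the second the obstruction can occur at any integer $\theta$.

\subsection{Transport by a space of polynomials}\mbox{}\\
Let $1,p_1,\dots,p_r$ be linearly independent homogeneous polynomials on $\R^m$ whose span $\mathscr V$ is invariant under translations. Consider
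$$\Delta_x+\sum_{i=1}^rp_i(x)\,\partial_{y_i}-\partial_t .$$
The algebra $\g$ is spanned by the $\partial_{x_j}$, by $Y$ and by the $x$-derivatives of $Y$. It is nilpotent, and its dimension and rank both equal $m+r+1$. So the operator is left invariant, and it is bigraded.

For $\theta>0$ the elements of $\mathfrak a_\theta$ commute with $Y$. For $\theta=0$ the polynomials \eqref{crit} are exactly the elements of $\mathscr V$. Hence (C) holds if and only if no non-constant element of $\mathscr V$ is bounded below. This is true when $\mathscr V$ consists of harmonic polynomials. It is false for $\partial_x^2+x\partial_{y_1}+x^2\partial_{y_2}-\partial_t$.

\subsection{Operators with one diffusion field}\mbox{}\\
For $m=1$ only the Kolmogorov chains satisfy (C).

\begin{theorem}
A left invariant bigraded operator $X^2+Y$ satisfies {\rm(C)} if and only if the fields $A_j=(\ad Y)^jX$, $j\ge0$, commute with each other.
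\end{theorem}

\begin{proof}
If they commute, then $\nn$ is abelian and every polynomial \eqref{crit} is affine. So (C) holds.

Otherwise, let $k$ be the least integer with $\g_{2,k}\ne0$. This space is spanned by the $[A_i,A_j]$ with $i+j=k$. Applying $\ad Y$ to $\g_{2,k-1}=0$ gives $[A_i,A_j]=-[A_{i+1},A_{j-1}]$ for $j\ge1$. Hence $k=2\theta+1$ is odd and $\g_{2,k}$ is spanned by $Z=[A_\theta,[A_\theta,Y]]$. Let $\lambda(Z)=2$, and let $\lambda$ vanish on the other summands of $\g$. All weights are integers, so $\kk_\theta$ is the part of weight at most $0$, and $\lambda$ vanishes on it. If $A\in\mathfrak a_\theta$ has the component $sA_\theta$ in $\g_{1,\theta}$, then \eqref{crit} equals $s^2$. So (C) fails.
\end{proof}

\end{document}
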